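# $E_0$-semigroups on the hyperfinite II$_1$ factor and braided tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A CCR flow is determined up to cocycle conjugacy by its index, which is the dimension of a Hilbert space. We show that on the hyperfinite II$_1$ factor this Hilbert space can be replaced by an object of a braided tensor category, and that the category then becomes part of the invariant.

For every unitary braided fusion category $\mathcal C$ which is not symmetric, and every admissible object $X$ of $\mathcal C$, we construct an $E_0$-semigroup on the hyperfinite II$_1$ factor. The category, its braiding and the object can all be recovered from the semigroup, and together they classify these semigroups up to cocycle conjugacy. It follows that every nontrivial unitary modular tensor category is the category of superselection sectors of a diffeomorphism covariant local net of hyperfinite II$_1$ factors on the line.

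## Introduction

The index theory of $E_0$-semigroups on $\mathcal B(H)$ rests on one family of examples. The CCR flow acts on the Fock space over $L^2(\mathbb R_+;\mathcal E)$, and its cocycle conjugacy class determines and is determined by the dimension of $\mathcal E$ [2]. Arveson showed in [3] that the minimal dilation of a unital completely positive semigroup with bounded generator is always of this kind, and that $\mathcal E$ can be read off from the generator.

Powers [20] began the subject on factors of type II$_1$ at the same time as on $\mathcal B(H)$, but much less is known there. The standard examples on the hyperfinite factor are the Clifford flows and their even parts. Alevras [1] computed a numerical index for them, and Margetts and Srinivasan [18] proved that within each family they are distinguished by their rank. So these examples too are labelled by the dimension of a Hilbert space.

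In this paper we show that a much richer structure takes the place of $\mathcal E$. The relative commutants of an $E_0$-semigroup form a net of algebras on the half-line. We consider the localized bimodules of this net, and we define an index which is itself such a bimodule. Every non-symmetric unitary braided fusion category occurs in this way on the hyperfinite II$_1$ factor, and the category together with the index is a complete invariant for the semigroups we construct (Theorem 1.4). The commutant index of [20], [1], [4] turns out to be the global dimension of the category.

The same construction realizes every nontrivial unitary modular tensor category by a covariant local net (Corollary 6.1). For conformal nets the corresponding realization problem is a well-known open question. We do not settle it, since our nets have an invariant trace in place of a vacuum of positive energy. On the lattice, the chains attached to fusion categories have Drinfeld centers as their sector categories [12], and attempts to pass from such chains to the continuum have met the obstruction of [13]. The nets below have a continuous covariance group, and their sector categories need not be centers.

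Several ingredients have precedents. Fock spaces with an exchange operator depending on position appear in [6], [16], [5], [9]. The role of crossing symmetry in making left and right fields commute is explained in [8], and for bimodules in [15]. Our notion of sector adapts those of Doplicher, Haag and Roberts [10] and C. Jones [12], and the use of two intervals in §4 follows Longo and Rehren [17] and Kawahigashi, Longo and Müger [14].

Two points require new arguments: the computation of relative commutants (§3), and hyperfiniteness (§5). The second contrasts with the case of strictly contractive exchange operators, where the field algebras are typically not injective [19], [21].

## 1. Local algebras, sectors, and the index

All von Neumann algebras have separable predual, and $\tau$ denotes the trace. A bimodule is a Hilbert space with commuting normal actions, and tensor products of bimodules are relative tensor products. Two $E_0$-semigroups $\alpha,\beta$ are *cocycle conjugate* if $\beta$ is conjugate to $\operatorname{Ad}u_t\circ\alpha_t$, where $(u_t)$ is a strongly continuous family of unitaries with $u_{s+t}=u_s\alpha_s(u_t)$.

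Let $\alpha$ be an $E_0$-semigroup on a II$_1$ factor $M$. Its local algebras are
$$M(s,t)=\alpha_s(M)\cap\alpha_t(M)',\qquad M(s,\infty)=\alpha_s(M),\qquad 0\le s<t<\infty .$$
We call $\alpha$ **regular** if the algebras $M(0,t)$ generate $M$. The following observation is essentially in [18, §9].

**Lemma 1.1.** *Regular $E_0$-semigroups which are cocycle conjugate are conjugate.*

*Proof.* Suppose that $\alpha$ and $\beta_t=\operatorname{Ad}u_t\circ\alpha_t$ are both regular. Then $\operatorname{Ad}u_t$ maps $M(0,t)$ onto the corresponding algebra of $\beta$. These maps are compatible, because $u_t^*u_{t+r}\in\alpha_t(M)$, and they preserve the trace. Hence they extend to an automorphism $\theta$ of $M$. For $a\in M(0,t)$ we have $\alpha_s(a)\in M(0,s+t)$, and so
$$\theta\alpha_s(a)=u_s\alpha_s(u_tau_t^*)u_s^*=\beta_s\theta(a).\qquad\square$$

Let $\mathcal H$ be an $M$-bimodule and let $I=(s,t)$ with $0<s<t<\infty$. We write $\mathcal H(I)$ for the space of vectors which commute with $M(0,s)$ and with $M(t,\infty)$, and $P_I$ for the projection onto it. The notation $I<J$ means that $I$ lies to the left of $J$.

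**Definition 1.2.** A **sector** of $\alpha$ is a bifinite $M$-bimodule $\mathcal H$ such that $\mathcal H(I)M$ is total in $\mathcal H$ for every such $I$. A braiding $\sigma$ of the sectors is **local** if
$$\sigma(\xi\otimes\eta)=\eta\otimes\xi$$
whenever $\xi\in\mathcal H(I)$ and $\eta\in\mathcal K(J)$ are bounded vectors and $I<J$. If the sectors are closed under tensor products and have exactly one local braiding, we write $\operatorname{Sect}(\alpha)$ for the resulting braided category.

For a nontrivial irreducible sector $\mathcal H$, consider its space of additive vectors,
$$\mathcal H^{\rm add}=\{\xi\in\mathcal H(1,2):\ \xi=P_{(1,r)}\xi+P_{(r,2)}\xi\ \text{ for all }1<r<2\}.$$
Let $m(\mathcal H)$ be the least number of additive vectors whose images under the projections $P_I$, $I\subseteq(1,2)$, span a closed subspace containing $\mathcal H^{\rm add}$. The **index** of $\alpha$ is the bimodule
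$$\operatorname{ind}\alpha=\bigoplus_{\mathcal H}m(\mathcal H)\,\mathcal H ,$$
summed over the classes of nontrivial irreducible sectors. By Lemma 1.1, the pair $(\operatorname{Sect}(\alpha),\operatorname{ind}\alpha)$ is a cocycle conjugacy invariant of regular $E_0$-semigroups.

Now let $\mathcal C$ be a unitary braided fusion category, with braiding $c$. We write $T^\dagger$ for the adjoint of a morphism, $d_Y$ for the dimension of an object, and $\dim\mathcal C=\sum d_Y^2$, the sum being over the simple objects. An object $Y$ is *transparent* if $c_{Y',Y}c_{Y,Y'}=1$ for every $Y'$.

**Definition 1.3.** The pair $(\mathcal C,X)$ is **admissible** if $X\ne0$ and the following hold.

1. Every simple object occurs in some tensor power of $X$.
2. No simple summand of $X$ is transparent.
3. $X$ is real: there is a morphism $e:X\otimes X\to\mathbf 1$ with $(e\otimes1)(1\otimes e^\dagger)=1$ and $ee^\dagger=d_X$.

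*Remark.* Every $\mathcal C$ which is not symmetric has an admissible object, namely $V\oplus\bar V$, where $V$ is the sum of the non-transparent simple objects. Only condition 1 needs checking. Let $T$ and $Y$ be simple, with $T$ transparent and $Y$ not. A simple summand $Y'$ of $T\otimes Y$ is not transparent, because $Y$ occurs in $\bar T\otimes Y'$. And $T$ occurs in $Y'\otimes\bar Y$.

Our principal result is the following.

**Theorem 1.4.** *For every admissible pair $(\mathcal C,X)$ there is a regular $E_0$-semigroup $\alpha=\alpha^{\mathcal C,X}$, acting on the hyperfinite II$_1$ factor $M$, with the following properties.*

1. *There is a unitary braided equivalence of $\mathcal C$ onto $\operatorname{Sect}(\alpha)$ which carries $X$ to $\operatorname{ind}\alpha$.*
2. *For every $t>0$ we have $[M:\alpha_t(M)\vee(\alpha_t(M)'\cap M)]=\dim\mathcal C$.*
3. *$\alpha^{\mathcal C,X}$ and $\alpha^{\mathcal C',X'}$ are cocycle conjugate if and only if there is a unitary braided equivalence $\mathcal C\to\mathcal C'$ which carries $X$ to an object isomorphic to $X'$.*

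## 2. Braided Fock spaces and field algebras

Fix an admissible pair $(\mathcal C,X)$. Let $\mathcal D$ be $\mathcal C$ with its arrows reversed and the same tensor product. Its braiding $c_{Y,Y'}$ is the arrow $c_{Y',Y}$ of $\mathcal C$. The pair $(\mathcal D,X)$ is again admissible, and from now on all morphisms are those of $\mathcal D$.

By the theorem of Hayashi and Yamagami [11], a unitary fusion category is equivalent to a full tensor subcategory of the bifinite bimodules over the hyperfinite II$_1$ factor $N$. We regard $\mathcal D$ as such a subcategory, and we extend its braiding by naturality to Hilbert direct sums of objects.

We recall some standard facts about bifinite bimodules. The bounded vectors $Y^\circ$ of $Y$ carry an $N$-valued right inner product $\langle\xi|\eta\rangle$, linear in $\eta$. There is a finite *right basis* $(\xi_i)$, meaning that $\xi=\sum\xi_i\langle\xi_i|\xi\rangle$ for all $\xi\in Y^\circ$. Similarly there are a left inner product ${}_N\langle\xi,\eta\rangle$ and finite left bases. The space $(Y\otimes Y')^\circ$ is the algebraic tensor product of $Y^\circ$ and $Y'^\circ$ over $N$.

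The left and right dimensions are positive characters of the fusion ring, so both equal $d_Y$. Consequently the trace
$$\operatorname{Tr}T=\sum_i\langle T\xi_i,\xi_i\rangle,\qquad T\in\operatorname{End}(Y),$$
is the same for right bases and for left bases.

The morphisms $e$ of Definition 1.3 correspond to the *conjugations* of $X$, that is, to the antiunitary involutions with $\overline{a\xi b}=b^*\bar\xi a^*$. The correspondence is $e(\xi\otimes\eta)=\langle\bar\xi|\eta\rangle$. We fix a conjugation and a right basis $(\xi_i)$ of $X$. Then $(\bar\xi_i)$ is a left basis, and
$$\gamma=e^\dagger(1)=\sum_i\xi_i\otimes\bar\xi_i$$
is a central vector of $X\otimes X$.

Write $c_i$ and $e_i$ for $c_{X,X}$ and $e$ acting in the places $i,i+1$ of a tensor power of $X$. Naturality of the braiding gives $e_1c_2^{\pm1}=e_2c_1^{\mp1}$. By induction, for any signs $\epsilon_i$,
$$e_1c_2^{\epsilon_1}c_3^{\epsilon_2}\cdots c_{k+1}^{\epsilon_k}=e_{k+1}c_k^{-\epsilon_k}\cdots c_1^{-\epsilon_1}\qquad\text{on }X^{\otimes(k+2)}.\tag{2.1}$$

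Let $Z=\mathbb R\times\{1,2\}$ with Lebesgue measure. We call the two coordinates of a point its *time* and its *colour*. The second colour is needed only in §5. On $L^2(Z^k;X^{\otimes k})$ define
$$(T_i\Psi)(\dots,z_i,z_{i+1},\dots)=c_i^{\operatorname{sgn}(t_{i+1}-t_i)}\Psi(\dots,z_{i+1},z_i,\dots),$$
where $t_i$ is the time of $z_i$.

The $T_i$ are unitary involutions and bimodule maps. For signs $a,b,g$, the braid relation implies $c_1^ac_2^bc_1^g=c_2^gc_1^bc_2^a$ unless $a=g=-b$. That exception cannot arise from an ordering of three times. Hence the $T_i$ define a representation of the symmetric group.

Let $\Pi_k$ be the projection onto the space $F_k$ of invariant vectors, and put
$$F=\bigoplus_{k\ge0}F_k,\qquad F_0=L^2(N),\qquad\Omega=1\in F_0 .$$
An element of $F_k$ is determined by its restriction to $\{t_1<\dots<t_k\}$, and this restriction is arbitrary.

Let $h$ be a finite sum of vectors $f\otimes\xi$ with $f\in L^2(Z)$ and $\xi\in X^\circ$, and extend the conjugation by $\overline{f\otimes\xi}=\bar f\otimes\bar\xi$. Let $L_h$ and $R_h$ be the bounded operators of tensoring with $h$ on the left and on the right. On $F_k$ put
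$$\ell(h)=\sqrt{k+1}\,\Pi_{k+1}L_h,\qquad r(h)=\sqrt{k+1}\,\Pi_{k+1}R_h .$$
On the algebraic sum of the $F_k$ define the left and right fields
$$s(h)=\ell(h)+\ell(\bar h)^*,\qquad s'(h)=r(h)+r(\bar h)^* .$$
The left field commutes with the right action of $N$, and $s(ahb)=a\,s(h)\,b$. The right field has the symmetric properties.

**Lemma 2.1.** *The operators $s(h)$ and $s'(h')$ commute.*

*Proof.* The two creation operators commute, and so do the two annihilation operators. For $\Psi\in F_k$ we have
$$(k+1)\Pi_{k+1}R_{h'}\Psi=(1+T_k+T_{k-1}T_k+\dots+T_1\cdots T_k)R_{h'}\Psi .$$
When $L_{\bar h}^*$ is applied, all terms but the last add up to $r(h')\ell(\bar h)^*\Psi$. This and the symmetric computation give, on $F_k$,
$$[\ell(\bar h)^*,r(h')]=L_{\bar h}^*T_1\cdots T_kR_{h'},\qquad[\ell(h),r(\bar h')^*]=-R_{\bar h'}^*T_k\cdots T_1L_h .$$

Take $h=f\otimes\xi$ and $h'=g\otimes\eta$. For a point $z$ with time $t$, put $\epsilon_i=\operatorname{sgn}(t_i-t)$. The first commutator sends $\Psi$ to the function
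$$\int f(z)g(z)\,e_1c_2^{\epsilon_1}\cdots c_{k+1}^{\epsilon_k}\big(\xi\otimes\Psi(z_1,\dots,z_k)\otimes\eta\big)\,dz .$$
The second sends $\Psi$ to minus the same integral, with the right side of (2.1) in place of the left side. So the two commutators cancel. $\square$

The fields have norm $O(\sqrt{k+1})$ on $F_k$. Thus for $h=\bar h$ they are essentially self-adjoint, and their exponential series converge on each $F_k$. By Lemma 2.1, the unitaries $e^{is(h)}$ and $e^{is'(h')}$ commute.

For measurable $S\subseteq Z$, let $W(S)$ be the von Neumann algebra generated by the left action of $N$ and the unitaries $e^{is(h)}$, with $h=\bar h$ supported in $S$. Let $F(S)\subseteq F$ be the space of functions supported in the sets $S^k$, and put $W=W(Z)$.

The top component of $s(h_1)\cdots s(h_k)\Omega$ is a nonzero multiple of $\Pi_k(h_1\otimes\dots\otimes h_k)$. By induction on $k$, it follows that $W(S)\Omega$ is dense in $F(S)$. In the same way $\Omega$ is cyclic for the algebra generated on the right, so it is separating for $W$.

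Since $s(h)\Omega=h=s'(h)\Omega$, each generator $g$ of $W$ has a partner $g'\in W'$ with $g\Omega=g'\Omega$ and $g^*\Omega=g'^*\Omega$. Hence $\langle ag\Omega,\Omega\rangle=\langle ga\Omega,\Omega\rangle$ for all $a\in W$. Thus $\Omega$ defines a faithful normal trace $\tau$, and $F(S)=L^2(W(S))$.

The conditional expectation $E_S$ onto $W(S)$ is given by restriction of functions, so
$$E_SE_{S'}=E_{S\cap S'}.\tag{2.2}$$
We write $E_N$ for $E_\emptyset$. The fields belong to the $*$-algebra $\widetilde W(S)=\bigcap_{p<\infty}L^p(W(S))$.

A **multiplet** of type $Y\in\mathcal D$ in $S$ is an $N$-bimodule map $u:Y^\circ\to\widetilde W(S)$. We call it *bounded* if its values lie in $W(S)$. Because $\operatorname{End}(Y)$ is finite dimensional, every multiplet extends to a bounded operator $Y\to F(S)$. For two multiplets of the same type,
$$E_N(v(\xi)^*u(\eta))=\langle\xi|v^\dagger u\eta\rangle .$$
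Multiplets are multiplied by the rule $uv(\xi\otimes\eta)=u(\xi)v(\eta)$. A multiplet of trivial type is the same as an element of $\widetilde W$ which commutes with $N$. Such elements are called **neutral**.

**Lemma 2.2.** *If $S$ and $S'$ are disjoint, multiplication extends to a unitary*
$$F(S)\otimes_NF(S')\to F(S\cup S').$$
*Suppose moreover that the times in $S$ precede those in $S'$. If $u$ is a multiplet of type $Y$ in $S$ and $v$ is a multiplet of type $Y'$ in $S'$, then*
$$vu=uv\circ c_{Y',Y}.\tag{2.3}$$
*In particular, the neutral elements in either set commute with the whole algebra of the other.*

*Proof.* Restrict $\Psi\in F_{k+l}(S\cup S')$ to $S^k\times S'^l$ and multiply by $\binom{k+l}{k}^{1/2}$. These maps form a unitary from $F(S\cup S')$ onto $F(S)\otimes_NF(S')$. For $h$ supported in $S$, this unitary carries $\ell(h)^*$ to $\ell(h)^*\otimes1$, and hence $s(h)$ to $s(h)\otimes1$. So it carries $ab\Omega$ to $a\Omega\otimes b\Omega$ for $a\in W(S)$ and $b\in W(S')$. This proves the first assertion.

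If $S$ precedes $S'$, invariance under the $T_i$ says that the restriction of $\Psi$ to $S^k\times S'^l$ is $c_{X^{\otimes l},X^{\otimes k}}$ applied to its restriction to $S'^l\times S^k$. Thus the two multiplication unitaries differ by $c_{F(S'),F(S)}$, and (2.3) follows by naturality. For the last assertion, apply (2.3) to a neutral element and a multiplet $\xi\mapsto s(f\otimes\xi)$. $\square$

An orientation preserving diffeomorphism $\varphi$ of $\mathbb R$ acts unitarily on $L^2(Z)$. Its tensor powers commute with the $T_i$, so it induces a trace preserving automorphism of $W$ which fixes $N$ and carries $W(S)$ onto $W(\varphi S)$. This action is continuous. The interchange of the two colours also induces an automorphism.

Until §5 we use only the first colour, and identify $S\subseteq\mathbb R$ with $S\times\{1\}$. We put
$$M(S)=N'\cap W(S),\qquad M=M(0,\infty),$$
and we let $\alpha_t=\alpha^{\mathcal C,X}_t$ be the restriction to $M$ of translation by $t$. For a bounded interval $I$, the formula
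$$x_I(\xi)=s(|I|^{-1/2}1_I\otimes\xi)$$
defines an isometric multiplet of type $X$. The $L^p$ norms of $x_I(\xi)$ do not depend on $I$.

## 3. Relative commutants

The next result is where we use the absence of transparent summands.

**Theorem 3.1.** *Let $I\subseteq\mathbb R$ be an open interval. A vector of $F(\mathbb R)$ commutes with $M(I)$ if and only if it belongs to $F(\mathbb R\setminus I)$.*

*Proof.* One direction is contained in Lemma 2.2. The vectors commuting with $M(I)$ form the $L^2$ space of $M(I)'\cap W(\mathbb R)$, so for the other it suffices to consider a bounded element $z$ of this algebra.

Fix $s<t$ in $I$. For small $\delta>0$ put
$$x=x_{(s-\delta,s)},\qquad x'=x_{(t,t+\delta)},\qquad w=xx'(\gamma).$$
The element $w$ is affiliated with $M(I)$, and $\|w\|_4$ is bounded independently of $\delta$. Let $z_\delta$ be the expectation of $z$ onto the algebra of the complement of the two small intervals. Then $z_\delta\to z$ in $L^4$. Since $z$ commutes with $w$, we obtain
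$$\|wz_\delta-z_\delta w\|_2\to0\qquad(\delta\to0).\tag{3.1}$$

We now compute this commutator. If $u$ is a multiplet of type $Y$ in $(s,t)$, then by (2.3)
$$wu=xux'\circ(1\otimes c_{X,Y})(e^\dagger\otimes1),\qquad uw=xux'\circ(c_{Y,X}\otimes1)(1\otimes e^\dagger).$$
Naturality gives $(1\otimes c_{X,Y})(e^\dagger\otimes1)=(c_{X,Y}^{-1}\otimes1)(1\otimes e^\dagger)$. Therefore
$$wu-uw=xux'\circ D_Y,\qquad D_Y=\big((c_{X,Y}^{-1}-c_{Y,X})\otimes1\big)(1\otimes e^\dagger).$$
For simple $Y$, the morphism $D_Y$ is a multiple of an isometry. By Frobenius reciprocity it vanishes exactly when $c_{X,Y}c_{Y,X}=1$. Since $X$ generates the category, this happens exactly when $Y$ is transparent.

The element $w$ commutes with $W(-\infty,s-\delta)$ and with $W(t+\delta,\infty)$. So on the space
$$F(-\infty,s-\delta)\otimes F(s,t)\otimes F(t+\delta,\infty),$$
the commutator with $w$ is $1\otimes D_{F(s,t)}\otimes1$ followed by an isometry. We have checked this on products of polynomials in the fields. It extends to $z_\delta$, because the inner product of $wz-zw$ with a fixed element of $\widetilde W$ is $L^2$-continuous in $z$.

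Let $Q$ be the projection of $F(\mathbb R)=F(-\infty,s)\otimes F(s,t)\otimes F(t,\infty)$ which selects the non-transparent isotypic components of the middle factor. We have shown that
$$\|wz_\delta-z_\delta w\|_2\ge\kappa\|Qz_\delta\|_2,$$
with $\kappa>0$ independent of $\delta$. By (3.1), $Qz=0$.

The one-particle subspace $L^2(s,t)\otimes X$ of $F(s,t)$ has only non-transparent components. Hence $z$ vanishes on the configurations which have exactly one point in $(s,t)$. Almost every configuration which meets $I$ is of this kind for some rational $s<t$ in $I$. Thus $z\in F(\mathbb R\setminus I)$. $\square$

**Corollary 3.2.** *For every open interval $I$ we have $M(I)'\cap W(I)=N$, and $M(I)$ is a II$_1$ factor. The semigroup $\alpha$ is a regular $E_0$-semigroup, and its local algebras in the sense of §1 are the algebras $M(s,t)$ of §2.*

*Proof.* The first formula follows from the theorem. It shows that the center of $M(I)$ lies in $N\cap N'=\mathbb C$. The algebra $M(I)$ is infinite dimensional, since $F_2(I)$ has infinitely many independent central vectors. We have $\alpha_t(M)=M(t,\infty)$, and the theorem identifies its relative commutant in $M(s,\infty)$ as $M(s,t)$. Finally, $E_{(0,t)}$ tends to the identity on $M$ as $t\to\infty$. $\square$

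## 4. The sectors

For $Y\in\mathcal D$ and an open interval $I$, let $\mathcal H_Y(I)$ be the space of bounded $N$-bimodule maps $u:Y\to F(I)$, with inner product $\langle u,v\rangle=\operatorname{Tr}(v^\dagger u)$. It is an $M(I)$-bimodule under multiplication of values. Put $\mathcal H_Y=\mathcal H_Y(0,\infty)$. By Theorem 3.1, the notation $\mathcal H_Y(I)$ agrees with that of §1.

It is convenient to use coordinates. Choose a left basis $\eta_1,\dots,\eta_m$ of $Y$. The formula $\rho(n)_{ij}={}_N\langle\eta_in,\eta_j\rangle$ defines a $*$-homomorphism $\rho:N\to M_m(N)$. The elements $u$ of $\mathcal H_Y(I)$ correspond to the columns $U=(u(\eta_i))$ over $F(I)$ which satisfy
$$Un=\rho(n)U,\qquad n\in N.$$
The right $M(I)$-valued inner product is $V^*U$, and the bounded vectors are the bounded multiplets.

**Lemma 4.1.** *For every $Y$ and $I$ there are finitely many bounded $V_j\in\mathcal H_Y(I)$ with $\sum_jV_jV_j^*=\rho(1)$.*

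*Proof.* We may assume that $Y$ is simple. Put $p=\rho(1)$. Let $B$ be the commutant of $\{n\oplus\rho(n):n\in N\}$ in the corner of $M_{m+1}(W(I))$ determined by $1\oplus p$. This is a finite von Neumann algebra. Its corner under $1\oplus0$ is the factor $M(I)$, and its off-diagonal entries are the bounded elements of $\mathcal H_Y(I)$.

The central support of $1\oplus0$ is $1\oplus q$, where $q$ is the join of the left supports of these elements. Since $Y$ occurs in some $X^{\otimes k}$, it occurs in $F(I)$, and polar decomposition shows that $q\neq0$.

The projection $q$ commutes with the diagonal action of $M(I)$. By Corollary 3.2 its entries lie in $N$. It also commutes with $\rho(N)$, so it corresponds to an endomorphism of $Y$, and therefore $q=p$. Thus $B$ is a finite factor. So $0\oplus p$ is a finite sum of projections subequivalent to $1\oplus0$, as required. $\square$

For $I\subseteq(0,\infty)$ and $U\in\mathcal H_Y$ we have $U=\sum V_j(V_j^*U)$. So $(V_j)$ is a right basis of $\mathcal H_Y$, and it can be localized in any prescribed interval. It is also a right basis of $\mathcal H_Y(I)$ over $M(I)$. In both cases the right dimension is $\sum\tau(V_j^*V_j)=d_Y$. Taking adjoints of values exchanges left and right and replaces $Y$ by $\bar Y$. Hence each $\mathcal H_Y$ is bifinite, and is a sector.

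**Proposition 4.2.** *The assignments $Y\mapsto\mathcal H_Y$ and $T\mapsto(u\mapsto u\circ T)$ define a fully faithful unitary tensor functor from $\mathcal C$ to the sectors of $\alpha$. It carries the braiding of $\mathcal C$ to the only local braiding of its image.*

*Proof.* If $(\eta_i)$ and $(\eta'_j)$ are left bases of $Y$ and $Y'$, then $(\eta_i\otimes\eta_j')$ is a left basis of $Y\otimes Y'$. It follows that $u\otimes u'\mapsto uu'$ is an isometric bimodule map
$$\mathcal H_Y\otimes_M\mathcal H_{Y'}\to\mathcal H_{Y\otimes Y'}.$$
These maps are natural and associative. To see that they are onto, let $w\in\mathcal H_{Y\otimes Y'}$, and let $v_j$ be the multiplets given by Lemma 4.1. The formula $w_j(\eta')=\sum_iv_j(\eta_i)^*w(\eta_i\otimes\eta')$ defines elements of $\mathcal H_{Y'}$, and $w=\sum v_jw_j$.

Let $\theta:\mathcal H_Y\to\mathcal H_{Y'}$ be a bimodule map, and put $\Theta=\sum\theta(V_j)V_j^*$. Then $\theta(U)=\Theta U$ for bounded $U$, and $\Theta$ intertwines $\rho$ with $\rho'$. Since $\theta$ is a left module map, $\Theta$ commutes with $M$. By Theorem 3.1 its entries lie in $L^2(N)$, so $\Theta$ is the matrix of a morphism $Y'\to Y$. Thus the functor is full. It is faithful by Lemma 4.1.

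For bounded $u\in\mathcal H_Y(I)$ and $v\in\mathcal H_{Y'}(J)$ with $I<J$, formula (2.3) says that composition with $c_{Y',Y}$ sends $u\otimes v$ to $v\otimes u$. So the image of the braiding is local. By Lemma 4.1 the vectors $u\otimes v$ generate $\mathcal H_Y\otimes_M\mathcal H_{Y'}$ as a right module, so there is no other local braiding. $\square$

Let $I<J$ be disjoint intervals, possibly adjacent. Taking central vectors in $F(I\cup J)=F(I)\otimes_NF(J)$ gives
$$L^2(M(I\cup J))\cong\bigoplus_{Y\text{ simple}}\mathcal H_{\bar Y}(I)\otimes\mathcal H_Y(J),\tag{4.1}$$
where the tensor products on the right are over $\mathbb C$. By Lemma 2.2, this is an isomorphism of bimodules over $M(I)\vee M(J)\cong M(I)\,\bar\otimes\,M(J)$. The summand indexed by $Y$ is spanned by the elements $U^*U'$, with bounded $U\in\mathcal H_Y(I)$ and $U'\in\mathcal H_Y(J)$.

**Corollary 4.3.** *If $I$ and $J$ are disjoint intervals, then $M(I\cup J)$ is a factor and*
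$$[M(I\cup J):M(I)\vee M(J)]=\dim\mathcal C.$$
*If $I$ and $J$ overlap, then $M(I\cup J)=M(I)\vee M(J)$.*

*Proof.* In the disjoint case, $M(I\cup J)$ is a factor by Theorem 3.1, and we obtain the index by adding the dimensions in (4.1).

Now let $I=(a,c)$ and $J=(b,d)$ with $a<b<c<d$. Apply (4.1) to $(a,c)$ and $(c,d)$, and choose the $V_j$ in $(b,c)$. Then
$$U^*U'=\sum_j(U^*V_j)(V_j^*U')\in M(I)\vee M(J).\qquad\square$$

**Theorem 4.4.** *Every sector of $\alpha$ is isomorphic to some $\mathcal H_Y$.*

*Proof.* A summand of a sector is a sector, so let $\mathcal H$ be an irreducible one.

If $\xi,\xi'\in\mathcal H(I)$, their $M$-valued inner product commutes with the algebras on both sides of $I$. By Theorem 3.1 it is affiliated with $M(I)$. This has two consequences. First, cutting by spectral projections shows that the bounded vectors are dense in $\mathcal H(I)$. Second,
$$\mathcal H\cong\mathcal H(I)\otimes_{M(I)}L^2(M)\tag{4.2}$$
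as $M(I)$-$M$-bimodules. The same holds for each $\mathcal H_Y$.

Choose intervals $I=(s,t)<J$ and a nonzero bounded vector $\eta\in\mathcal H(J)$. The map $\xi\mapsto\langle\eta|\xi\rangle$ is a nonzero bounded right module map from $\mathcal H$ to $L^2(M)$, so it does not vanish on $\mathcal H(I)$. It is also a left $M(I)$-module map, because $\eta$ commutes with $M(I)$.

For $\xi\in\mathcal H(I)$, the vector $\langle\eta|\xi\rangle$ commutes with the algebras of the three intervals complementary to $I\cup J$. By Theorem 3.1 it lies in $L^2(M(I\cup J))$. According to (4.1), that space is a direct sum of copies of the $M(I)$-bimodules $\mathcal H_Y(I)$. We obtain a nonzero bounded $M(I)$-bimodule map
$$\theta:\mathcal H(I)\to\mathcal H_Y(I)$$
for some simple $Y$. By (4.2) it extends to a bounded $M(I)$-$M$-bimodule map $\theta:\mathcal H\to\mathcal H_Y$.

It remains to show that $\theta$ is a left $M$-module map. Let $I_0=(s_0,t_0)$ with $s<s_0<t_0<t$, and let $\xi\in\mathcal H(I_0)$. Then $\theta\xi\in\mathcal H_Y(I)$ commutes with $M(s,s_0)$ and with $M(t_0,t)$. By Theorem 3.1, $\theta\xi\in\mathcal H_Y(I_0)$. So for $a$ in $M(0,s_0)$ or $M(t_0,\infty)$, and $b\in M$,
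$$\theta(a\xi b)=\theta(\xi ab)=\theta(\xi)ab=a\,\theta(\xi b).$$
The vectors $\xi b$ are total. Hence $\theta$ commutes with the left actions of $M(0,s_0)$, $M(I)$ and $M(t_0,\infty)$. These generate $M$, by Corollary 4.3. Since $\mathcal H$ and $\mathcal H_Y$ are irreducible, they are isomorphic. $\square$

**Proposition 4.5.** *The index of $\alpha$ is $\mathcal H_X$.*

*Proof.* Let $Y$ be simple and nontrivial. An element of $\mathcal H_Y(1,2)$ has no component in $F_0$. The operator $P_{(1,r)}+P_{(r,2)}$ restricts it to the configurations which lie entirely on one side of $r$. Almost every configuration of two or more points is separated by a rational $r$. Hence
$$\mathcal H_Y^{\rm add}=L^2(1,2)\otimes\operatorname{Hom}(Y,X),$$
and $P_I$ acts on this space as multiplication by $1_I$. So $m(\mathcal H_Y)$ is the multiplicity of $Y$ in $X$. The trivial object is transparent, and therefore does not occur in $X$. $\square$

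## 5. Hyperfiniteness

The purpose of this section is to prove the following.

**Theorem 5.1.** *The algebra $W(\mathbb R)$ is injective. Consequently every $M(I)$ is the hyperfinite II$_1$ factor.*

We measure how strongly the fields of the two colours can be correlated, subject to each colour keeping its tracial distribution. By scale invariance, the best correlation over an interval is the same as over an interval twice as long. We show that, on the longer interval, a perturbation improves the correlation unless the fields are already reproduced almost perfectly.

Let $W^i=W(\mathbb R\times\{i\})$, and let $E_i$ be the expectation onto it. For a bounded interval $I$ write $\widetilde W[I]=\widetilde W(I\times\{1,2\})$. Let $x_I$ and $y_I$ be the isometric multiplets of §2 in the colours 1 and 2 respectively. We use three facts, in which $I$ and $J$ are disjoint intervals.

**(a)** A neutral element of $\widetilde W[I]$ commutes with $\widetilde W[J]$, and its image under $E_N$ is a scalar.

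**(b)** If $a\in\widetilde W[I]$ and $b\in\widetilde W[J]$, then $E(ab)=E(a)E(b)$ for each of $E=E_1,E_2,E_N$.

**(c)** $E_N$ annihilates the values of every multiplet of type $X$.

Here (a) follows from Lemma 2.2. For (b), use (2.2) to apply the expectation first over $J$ and then over $I$. Fact (c) holds because $X$ has no trivial summand.

A **coupling** over $I$ is a finite family $\mu=(\mu_k)$ of neutral elements of $\widetilde W[I]$ such that
$$E_1\Big(\sum_k\mu_k\mu_k^*\Big)=1=E_2\Big(\sum_k\mu_k^*\mu_k\Big).$$
For example, the family consisting of $1$ alone is a coupling. A coupling determines maps
$$\Phi_\mu(a)=E_2\Big(\sum\mu_k^*a\mu_k\Big),\quad a\in W^1;\qquad\Psi_\mu(b)=E_1\Big(\sum\mu_kb\mu_k^*\Big),\quad b\in W^2.$$
These are unital, completely positive, trace preserving $N$-bimodule maps, and they are adjoint to each other. In particular they are contractions on every $L^p$.

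Write $x=x_I$ and $y=y_I$, and define multiplets of type $X$ by
$$u_k=x\mu_k-\mu_k\Phi_\mu(x).$$
The map $b\mapsto(\mu_kb)_k$ is an isometry on $L^2(W^2)$, and $(u_k(\xi))_k$ is the component of $(x(\xi)\mu_k)_k$ orthogonal to its range. Therefore
$$E_2\Big(\sum_k\mu_k^*u_k(\xi)\Big)=0,\qquad\sum_k(x\mu_k)^\dagger u_k=A_\mu,\tag{5.1}$$
where
$$A_\mu=1-\Phi_\mu(x)^\dagger\Phi_\mu(x)\in\operatorname{End}(X)_+ .$$

For two families of neutral elements over $I$ with the same index set, put
$$G(\mu,\mu')=\sum_{k,j}\tau\big(\mu_k'^*\,x(\bar\xi_j)\,\mu_k\,y(\xi_j)\big)=\sum_k\operatorname{Tr}\big((\mu'_ky)^\dagger(x\mu_k)\big).$$
Computing the trace with $(\xi_j)$ instead of $(\bar\xi_j)$ shows that this form is hermitian. Put $G(\mu)=G(\mu,\mu)$. For couplings we have $|G(\mu)|\le d_X$. By covariance under affine maps, the supremum $G_*$ of $G$ over all couplings over $I$ does not depend on $I$.

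**Lemma 5.2.** *There is a constant $C$ such that, for every coupling $\mu$ and every $0<\varepsilon\le1$,*
$$G_*\ge G(\mu)+\varepsilon\operatorname{Tr}(A_\mu^2)-C\varepsilon^2 .$$

*Proof.* Take $I=(0,1)$ and $J=(1,2)$. Let $\theta$ be the automorphism which translates by $1$ and interchanges the colours. Then $x'=x_J=\theta(y)$ and $y'=y_J=\theta(x)$. The elements $\nu_l=\theta(\mu_l)^*$ form a coupling over $J$, and $G(\nu)=G(\mu)$. Define multiplets
$$v_l(\xi)=\theta(u_l(\bar\xi))^*=\nu_ly'(\xi)-\Psi_\nu(y'(\xi))\nu_l .$$
By (5.1) they satisfy $E_1(\sum_lv_l(\xi)\nu_l^*)=0$. Now define neutral elements over $(0,2)$ by
$$\zeta_{kl}=u_kv_l(\gamma)=\sum_iu_k(\xi_i)\,\theta(u_l(\xi_i))^*,\qquad\omega_{kl}=\mu_k\nu_l+\varepsilon\zeta_{kl}.$$
Below, all constants are independent of $\mu$ and $\varepsilon$.

*Step 1. The coupling conditions hold to first order.* By (a) and (b), the family $(\mu_k\nu_l)$ is a coupling. For the same reasons,
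$$E_1\Big(\sum\zeta_{kl}\nu_l^*\mu_k^*\Big)=\sum_iE_1\Big(\sum_ku_k(\xi_i)\mu_k^*\Big)E_1\Big(\sum_lv_l(\bar\xi_i)\nu_l^*\Big)=0,$$
$$E_2\Big(\sum\nu_l^*\mu_k^*\zeta_{kl}\Big)=\sum_iE_2\Big(\sum_k\mu_k^*u_k(\xi_i)\Big)E_2\Big(\sum_l\nu_l^*v_l(\bar\xi_i)\Big)=0 .$$
Hence, with $h_1=E_1(\sum\zeta_{kl}\zeta_{kl}^*)$ and $h_2=E_2(\sum\zeta_{kl}^*\zeta_{kl})$,
$$E_1\Big(\sum\omega_{kl}\omega_{kl}^*\Big)=1+\varepsilon^2h_1,\qquad E_2\Big(\sum\omega_{kl}^*\omega_{kl}\Big)=1+\varepsilon^2h_2 .$$

*Step 2. The elements $h_1,h_2$ are bounded in each $L^p$, uniformly in $\mu$.* The family $\zeta$ is a sum of a fixed number of families of the form
$$(a\,\mu_k\,b\,a'\,\nu_l\,b')_{k,l}.$$
Here $a,b$ lie over $I$ and $a',b'$ lie over $J$, while $a,a'$ have colour 1 and $b,b'$ have colour 2. All four have uniformly bounded $L^p$ norms, since $\Phi_\mu$ and $\Psi_\nu$ are contractions. It suffices to treat one such family.

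Removing colour 2 first over $J$, we find that its contribution to $h_1$ is
$$a\,E_1\Big(\sum_k\mu_k\,bwb^*\,\mu_k^*\Big)a^*,\qquad w=a'\,\Psi_\nu(b'b'^*)\,a'^* .$$
The element $bwb^*$ is affiliated with $W(S)$, where $S=(I\times\{2\})\cup(J\times\{1\})$. By (2.2), $E_S(\sum\mu_k^*\mu_k)=1$. So the positive unital map $z\mapsto E_1(\sum\mu_kz\mu_k^*)$ preserves the trace on $W(S)$, and it is a contraction on $L^p(W(S))$. Hölder's inequality now gives the bound for $h_1$. The argument for $h_2$ is the same, with the roles of the two colours and of the two intervals exchanged.

By the Cauchy–Schwarz inequality, it follows that
$$\Big|\sum_{k,l}\tau(\omega_{kl}^*a\,\omega_{kl}b)\Big|\le C\|a\|_4\|b\|_4,\qquad a\in\widetilde W^1,\ b\in\widetilde W^2.\tag{5.2}$$
The same estimate holds with $\zeta$ in place of $\omega$. In particular $|G(\zeta)|\le C$.

*Step 3. The gain.* The normalized multiplets over $(0,2)$ are $(x+x')/\sqrt2$ and $(y+y')/\sqrt2$. By (a), (b) and (c),
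$$G(\mu\nu)=\tfrac12\big(G(\mu)+G(\nu)\big)=G(\mu).$$
The quantity $2G(\zeta,\mu\nu)$ is the sum of four terms
$$\sum_{i,j,k,l}\tau\big(\nu_l^*\mu_k^*\,\hat x(\bar\xi_j)\,u_k(\xi_i)\,v_l(\bar\xi_i)\,\hat y(\xi_j)\big),\qquad\hat x\in\{x,x'\},\quad\hat y\in\{y,y'\}.$$
In each term we collect the factors over $I$ and the factors over $J$, using (a) and the trace property, and then apply (b) to $E_N$.

- For $(\hat x,\hat y)=(x,y)$, the factor over $J$ is $v_l(\bar\xi_i)\nu_l^*$. The term vanishes by (c).
- For $(x',y')$, the factor over $I$ is $\mu_k^*u_k(\xi_i)$. The term vanishes by (c).
- For $(x',y)$, first write $x'u_k=u_kx'\circ c_{X,X}$, by (2.3). The factors over $I$ then have the form $y(\xi_j)\sum_k\mu_k^*u_k(\xi)$ with $\xi\in X^\circ$. They are annihilated by $E_2$, by (5.1), so this term vanishes too.
- For $(x,y')$, the factors are $\sum_k\mu_k^*x(\bar\xi_j)u_k(\xi_i)$ and $\theta\big(\sum_lu_l(\xi_i)^*x(\xi_j)\mu_l\big)$. By (5.1), their expectations onto $N$ are $\langle\xi_j|A_\mu\xi_i\rangle$ and $\langle A_\mu\xi_i|\xi_j\rangle$.

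The last term is therefore
$$\sum_{i,j}\tau\big(\langle\xi_j|A_\mu\xi_i\rangle\langle A_\mu\xi_i|\xi_j\rangle\big)=\operatorname{Tr}(A_\mu^2).$$
We conclude that
$$G(\omega)\ge G(\mu)+\varepsilon\operatorname{Tr}(A_\mu^2)-C\varepsilon^2 .$$

*Step 4. Correction to a coupling.* Put $f_i=(1+\varepsilon^2h_i)^{-1/2}$. This is a neutral element of $W^i$ lying over $(0,2)$, and $0\le1-f_i\le\varepsilon^2h_i$. Let $\omega'_{kl}=f_1\omega_{kl}f_2$.

To pass from $G(\omega)$ to $G(\omega')$, each field $a$ of colour $i$ is replaced by $f_iaf_i$. By Step 2, $\|f_iaf_i-a\|_4\le C\varepsilon^2$. So (5.2) gives
$$|G(\omega')-G(\omega)|\le C\varepsilon^2.$$

Since $f_i\le1$, the neutral elements
$$p=1-E_1\Big(\sum\omega'_{kl}\omega_{kl}'^*\Big),\qquad q=1-E_2\Big(\sum\omega_{kl}'^*\omega'_{kl}\Big)$$
are positive. They have the same trace $\lambda$. If $\lambda=0$, then $\omega'$ is a coupling.

Otherwise, adjoin the element $\lambda^{-1/2}p^{1/2}q^{1/2}$ to the family $\omega'$. We have $E_1(q)=E_N(q)=\lambda$ and likewise $E_2(p)=\lambda$, so the enlarged family is a coupling. The new element contributes nothing to $G$. Indeed, its contribution involves only $E_N(p^{1/2}ap^{1/2})$ for fields $a$ of colour 1, and these vanish by (c). Thus $G_*\ge G(\omega')$, and the lemma follows. $\square$

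*Proof of Theorem 5.1.* Apply Lemma 5.2 to couplings with $G(\mu)\to G_*$. This gives $\limsup\operatorname{Tr}(A_\mu^2)\le C\varepsilon$ for every $\varepsilon$. So over any interval there are couplings with $\|A_\mu\|$ arbitrarily small.

The map $\Psi_\mu\Phi_\mu$ is a positive contraction on $L^2(W^1)$, and hence
$$\|x_I(\xi)-\Psi_\mu\Phi_\mu(x_I(\xi))\|_2^2\le\langle A_\mu\xi,\xi\rangle .$$
Divide $(-m,m)$ into intervals of length $2^{-m}$, choose a coupling over each, and multiply them. By (a) and (b), the product $\mu$ is a coupling. Its maps $\Phi_\mu,\Psi_\mu$ agree, over each small interval, with those of the coupling chosen there.

If the errors are chosen small enough, we obtain couplings $\mu^{(m)}$ for which the maps $\Theta_m=\Psi_{\mu^{(m)}}\Phi_{\mu^{(m)}}$ satisfy
$$\|\Theta_m(a)-a\|_2\to0\tag{5.3}$$
for $a=x_I(\xi)$, whenever $I$ is a dyadic interval and $\xi\in X^\circ$. The maps $\Theta_m$ also fix $N$.

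We claim that (5.3) holds for all $a\in W^1$. The Stinespring bimodule of $\Theta_m$ has a cyclic vector $\vartheta_m$ which is tracial on both sides, and
$$\|a\vartheta_m-\vartheta_ma\|^2=2\operatorname{Re}\langle a-\Theta_m(a),a\rangle\ge\|a-\Theta_m(a)\|_2^2 .$$
For self-adjoint $a\in\widetilde W^1$, the spectral theorem gives $\|e^{ia}\vartheta_m-\vartheta_me^{ia}\|\le\|a\vartheta_m-\vartheta_ma\|$. The bounded elements which asymptotically commute with $\vartheta_m$ form a von Neumann algebra. It contains $N$ and the exponentials of the self-adjoint dyadic fields, so it is all of $W^1$. This proves the claim.

Let $B$ be the commutant of the right action of $N$ on $L^2(W^1)$. It is injective, because $N$ is. By Lemma 2.2 we have $F=L^2(W^1)\otimes_NL^2(W^2)$, so $B$ acts on $F$ and commutes with the right action of $W^2$.

For a coupling $\mu$, let $L_k:L^2(W^2)\to F$ be left multiplication by $\mu_k$. Then
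$$T\longmapsto\sum_kL_k^*(T\otimes1)L_k$$
is a unital completely positive map from $B$ to $W^2$ which extends $\Phi_\mu$. Hence each $\Theta_m$ extends to a unital completely positive map $B\to W^1$. By (5.3), a point-weak\* cluster point of these extensions is a conditional expectation of $B$ onto $W^1$.

Therefore $W^1$ is injective, and so are its subalgebras $M(I)$. By Connes' theorem [7], an injective II$_1$ factor with separable predual is the hyperfinite one. $\square$

## 6. Classification

*Proof of Theorem 1.4.* By Corollary 3.2 and Theorem 5.1, $\alpha$ is a regular $E_0$-semigroup on the hyperfinite II$_1$ factor. Assertion 1 follows from Proposition 4.2, Theorem 4.4 and Proposition 4.5. Assertion 2 is Corollary 4.3 for the intervals $(0,t)$ and $(t,\infty)$. The "only if" part of assertion 3 follows from assertion 1 and Lemma 1.1.

For the converse, we show that the conjugacy class of $\alpha$ depends only on the equivalence class of $(\mathcal C,X)$. In particular it does not depend on the realization by bimodules, or on the choice of $e$.

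First let $j,j'$ be two conjugations of $X$. The unitary $U=j'j\in\operatorname{End}(X)$ satisfies $jUj=U^{-1}$, so its spectral projections commute with $j$. A square root $V$ of $U$ formed with these projections satisfies $VjV^{-1}=V^2j=j'$. Thus $e$ is unique up to a unitary automorphism of $X$. We may therefore assume that a given equivalence carries $(X,e)$ to $(X',e')$.

For $f\in L^2(0,\infty)$, let $x_f$ be the multiplet $\xi\mapsto s(f\otimes\xi)$. Let $\mathcal A$ be the span of the neutral elements
$$x_{f_1}\cdots x_{f_k}(\zeta),\qquad\zeta\in\operatorname{Hom}(\mathbf 1,X^{\otimes k}),\quad k\ge0 .$$
The product in $\mathcal A$ is given by the tensor product of the vectors $\zeta$. The involution reverses the functions, conjugates them, and acts on $\zeta$ by the duality defined by $e$. The trace is computed from the operators $\ell(h)$ and $\ell(h)^*$, so it is an integral of compositions of $\zeta$ with the morphisms $c_i^{\pm1}$ and $e_i$. All of these operations are preserved by the equivalence. Since the traces are faithful, we obtain a trace preserving $*$-isomorphism $\mathcal A\to\mathcal A'$ which commutes with translations.

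The algebra $\mathcal A$ is dense in $L^p(M)$ for every $p<\infty$. To see this, note that $\|s(h)\|_p=O(\sqrt p)$, so the exponential series of a field converges in every $L^p$. Hence the polynomials in the fields and $N$ are dense in $L^p(W(0,\infty))$. The expectation onto $M$ maps these polynomials onto $\mathcal A$, since it replaces $\zeta\in(X^{\otimes k})^\circ$ by its central component.

Our isomorphism preserves the $L^{2n}$ norms for all $n$. So it extends to a $*$-isomorphism between the algebras $\bigcap_pL^p$, and this extension preserves the elements with $\sup_p\|a\|_p<\infty$. Its restriction to these elements conjugates $\alpha^{\mathcal C,X}$ to $\alpha^{\mathcal C',X'}$. $\square$

A nontrivial modular category is not symmetric, so it has an admissible object. The exponential map identifies our net on $\mathbb R$ with the one on $(0,\infty)$. The results of §§2–5 can therefore be summarized as follows.

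**Corollary 6.1.** *Let $\mathcal C$ be a nontrivial unitary modular tensor category or, more generally, a unitary braided fusion category which is not symmetric. There is a net $I\mapsto M(I)$ of hyperfinite II$_1$ factors, indexed by the open intervals of $\mathbb R$, with the following properties.*

1. *The orientation preserving diffeomorphisms of $\mathbb R$ act continuously and covariantly.*
2. *The algebras of disjoint intervals commute and generate their tensor product. The algebras of overlapping intervals generate the algebra of the union.*
3. *$M(I)$ is the relative commutant in $M(\mathbb R)$ of the algebras of the complementary half-lines.*
4. *For disjoint bounded intervals $I$ and $J$, the algebra $M(I)\vee M(J)$ has index $\dim\mathcal C$ in the relative commutant of the algebras of the complementary intervals.*
5. *The sectors of the net, with their local braiding, form a category equivalent to $\mathcal C$.*

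The braiding detects information which no dimension can detect, as the next corollary shows. The *opposite* of $\alpha$ is the same semigroup, acting on the opposite algebra.

**Corollary 6.2.** *There is an $E_0$-semigroup on the hyperfinite II$_1$ factor which has commutant index $(5+\sqrt5)/2$ and is not cocycle conjugate to its opposite.*

*Proof.* Let $\mathcal C$ be the Fibonacci category and let $X$ be its nontrivial simple object. This pair is admissible, and $\dim\mathcal C=(5+\sqrt5)/2$. The opposite algebra is isomorphic to the complex conjugate algebra. Hence passing to the opposite semigroup replaces the eigenvalues of the local braiding by their complex conjugates. The eigenvalues of $c_{X,X}$ are $e^{-4\pi i/5}$ and $e^{3\pi i/5}$, or else their conjugates. This pair is not invariant under complex conjugation. $\square$

*Remarks.* Theorem 1.4 shows that any classification of $E_0$-semigroups on the hyperfinite II$_1$ factor must contain the classification of unitary modular tensor categories. The theorem classifies the semigroups $\alpha^{\mathcal C,X}$ among themselves. We have not characterized them among all $E_0$-semigroups, in the way that complete spatiality characterizes the CCR flows.
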